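\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\LL}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\w}{\omega}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\SRM}{SRM}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\arity}{arity}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{cory}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[The spectra of recursive models]{The spectra of recursive models are exactly the $0^{(\omega+1)}$-limitwise monotonic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Spectrum of recursive models, strongly minimal theory, Hrushovski construction, limitwise monotonicity, true stages}
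\subjclass[2020]{03C57, 03D45, 03C30}

\begin{document}

\begin{abstract}
We determine which subsets of $\w+1$ are spectra of recursive models of uncountably categorical theories. Each of them is the spectrum of a flat, non-disintegrated, strongly minimal theory of a single ternary relation. In particular, every arithmetical set is a spectrum.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a complete theory in a recursive language which is uncountably categorical and not countably categorical. By Baldwin and Lachlan \cite{BL}, its countable models are classified by a dimension and can be listed as $M_0\prec M_1\prec\cdots\prec M_\w$. The \emph{spectrum of recursive models} of $T$ is
\[\SRM(T)=\{k\leq\w\mid M_k\text{ has a recursive presentation}\}.\]
The spectrum problem, which goes back to Goncharov \cite{Go}, is to describe the sets that arise in this way. Progress has come one family of examples at a time.

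\begin{thm}
Besides $\emptyset$ and $\w+1$, each of the following is the spectrum of a strongly minimal theory:
\begin{itemize}
\item $\{0\}$ \cite{Go}, $[0,n]$ \cite{Ku}, and $[0,\w)$ \cite{KNS};
\item $[1,\w]$ \cite{KNS}, and $[1,\alpha)$ for $2\leq\alpha\leq\w$ (Nies and Hirschfeldt, see \cite{Ni});
\item $\{\w\}$ \cite{HKS}, $\{0,\w\}$ \cite{A0w}, and $[0,n]\cup\{\w\}$ \cite{AM1}.
\end{itemize}
\end{thm}

To our knowledge, every spectrum found so far meets $[1,\w)$ in an initial segment, and it has been open whether even $\{2\}$ is a spectrum. The general upper bound, due to Nies \cite{Ni}, is that spectra are $\Sigma^0_3(0^{(\w)})$.

Much more is known under geometric hypotheses. See Andrews--Medvedev \cite{AMed} and Andrews--Lempp \cite{AL} for theories within the Zilber trichotomy. Hrushovski's counterexamples to the trichotomy \cite{Hr} are \emph{flat}: for finite-dimensional closed sets $E_1,\dots,E_q$,
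\[\dim\Big(\bigcup_i E_i\Big)\leq\sum_{\emptyset\neq I\subseteq\{1,\dots,q\}}(-1)^{|I|+1}\dim\Big(\bigcap_{i\in I}E_i\Big).\]
Andrews and Mermelstein \cite{AM1} obtained $[0,n]\cup\{\w\}$ with a flat, non-disintegrated, model complete theory in a finite signature. They then showed that little more can be done with such theories.

\begin{thm}[Andrews--Mermelstein \cite{AM2}]\label{AMflat}
The spectrum of a flat, non-disintegrated, model complete strongly minimal theory is an initial segment of $\w+1$, a set $[0,n]\cup\{\w\}$, the set $\{\w\}$, or a subset of $\{0,1,2\}$.
\end{thm}

In this paper we solve the spectrum problem. The answer uses a notion which already appears as a tool in \cite{KNS}.

\begin{defn}
A set $S\subseteq\w+1$ is \emph{$Y$-limitwise monotonic} if it is empty or there is a $Y$-recursive $f\colon\w^2\to\w$ with $S=\{\sup_x f(e,x)\mid e\in\w\}$. The suprema are taken in $\w+1$.
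\end{defn}

\begin{thm}\label{main}
For $S\subseteq\w+1$, the following are equivalent.
\begin{enumerate}
\item $S$ is the spectrum of an uncountably categorical theory.
\item $S$ is the spectrum of a flat, non-disintegrated, strongly minimal theory whose signature is one ternary relation symbol.
\item $S$ is $0^{(\w+1)}$-limitwise monotonic.
\end{enumerate}
\end{thm}

\begin{cory}\label{maincor}
Let $S\subseteq\w+1$.
\begin{enumerate}[(a)]
\item If $\w\in S$, then $S$ is a spectrum if and only if $S\cap\w$ is $\Sigma^0_3(0^{(\w)})$.
\item If $S\cap\w$ is $\Sigma^0_2(0^{(\w)})$, for instance finite or arithmetical, then $S$ is a spectrum.
\item Some $\Delta^0_3(0^{(\w)})$ subset of $\w$ is not a spectrum.
\end{enumerate}
\end{cory}

Our theories have all the properties of the theory in \cite{AM1} except model completeness, which Theorem \ref{AMflat} rules out in general.

Several ingredients come from earlier work. Coding a relation by the number of realizations of an algebraic extension is due to Andrews \cite{A0w,A0n}, who also used Hrushovski constructions to reach unbounded quantifier depth \cite{A13}. Our way of hiding a relation behind a quantifier is a form of Marker's \cite{Ma}. From \cite{AM1} we take unblockable extensions, the deliberate lowering of dimension during a construction, and the idea of luring an opponent with a relation that disappears in the limit. The recursive models are built with true stages in the sense of Montalb\'an \cite{Mo}.

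The main new device is a way to make the disappearing relation leave a permanent trace. While the relation seems to be present, the opponent must commit to Skolem witnesses for infinitely many formulas, of increasing quantifier depth, about one tuple. Those formulas remain true after the relation is gone, and together they say that the tuple does not have dimension exactly $k$. This excludes dimension $k$ while leaving room on both sides of it.

\section{Background}\label{background}

This section develops a variant of Hrushovski's construction \cite{Hr}. We include proofs because we allow weights and side conditions, and because Lemma \ref{counting} is needed later in its exact form.

\subsection{Notation}

Fix a countable relational signature in which every symbol has a positive arity and a positive integer \emph{weight}. Relations hold only of tuples of distinct elements. An \emph{edge} of a structure is an instance $Q(\bar a)$ of a relation, and its weight is that of $Q$. For finite $Y$, let $\delta(Y)$ be $|Y|$ minus the total weight of the edges lying in $Y$. For a set $\Delta$ of symbols, $\delta_\Delta$ counts only the edges with symbols in $\Delta$. For finite $\Delta$ and $h\in\w$, put
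\[d_{\Delta,h}(\bar x)=\min\{\delta_\Delta(Y)\mid \bar x\subseteq Y,\ |Y|\leq h\},\qquad\min\emptyset=\infty.\]
The condition $d_{\Delta,h}(\bar x)\leq m$ is first order.

We say $A$ is \emph{strong} in $B$, written $A\leq B$, if for every finite $Y\subseteq B\setminus A$ the edges which lie in $A\cup Y$ and meet $Y$ have total weight at most $|Y|$. We write $A\leq_{\Delta,h}B$ if this holds for $|Y|\leq h$ when only $\Delta$-edges are counted. In that case $\delta_\Delta(Y\cap A)\leq\delta_\Delta(Y)$ for all $Y\subseteq B$ of size at most $h$, so $A$ and $B$ agree about $d_{\Delta,h}$ on tuples from $A$.

As usual, $\leq$ is transitive. If $\delta\geq 0$ on all finite subsets of a structure, then its finite strong subsets are closed under intersection, each finite $A$ has a least finite strong superset $\cl(A)$, and
\[d(A):=\min\{\delta(Y)\mid A\subseteq Y\text{ finite}\}=\delta(\cl(A)).\]

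\begin{defn}
A \emph{pattern} is a finite structure $P$, partitioned into a \emph{base} $A$ and a non-empty \emph{body} $C$, such that:
\begin{itemize}
\item every edge meets $C$, and every point of $A$ is on an edge;
\item the edges have total weight $|C|$;
\item for $\emptyset\neq C'\subsetneq C$, the edges in $A\cup C'$ have total weight less than $|C'|$.
\end{itemize}
A \emph{copy} of $P$ in a structure is given by an injection which takes edges to edges with the same symbol. Copies are \emph{over the same base} if the injections agree on $A$, and \emph{disjoint} if their bodies are disjoint.
\end{defn}

If the base of $P$ is a subset of $E$, then $E\oplus P$ is obtained by attaching to $E$ a new body and the edges of $P$. We call this a \emph{primitive} extension of $E$. It is strong. Every finite strong extension is a chain of primitive extensions and additions of an isolated point. Indeed, if some non-empty set of new points leaves $\delta$ unchanged, a minimal such set gives a primitive extension. Otherwise any new point may be added first.

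\begin{obs}\label{itself}
In $E\oplus P$, a copy of a pattern whose base is in $E$ and whose body is outside $E$ consists of exactly the points and edges of the attached copy of $P$.
\end{obs}

\begin{lem}\label{counting}
Let $B\leq E$, and suppose $E$ contains more than $|A|$ disjoint copies of a pattern over the same base $A$. If they do not all lie in $B$, then one of them is \emph{clean over $B$}: its body $C$ is disjoint from $B$, and every edge of $E$ which lies in $A\cup C$ and meets $C$ belongs to the copy.
\end{lem}

\begin{proof}
Let the bodies be $C_1,\dots,C_q$. Let $w_i$ be the total weight of the edges which lie in $A\cup C_i$, meet $C_i$, and do not lie in $B$. No edge is counted twice, so $B\leq E$ gives
\[\sum_i w_i\leq|A\setminus B|+\sum_i|C_i\setminus B|.\]
If $C_i\cap B=\emptyset$, then $w_i\geq|C_i|$, with equality only if the copy is clean. If $C_i$ is partly in $B$, then $w_i>|C_i\setminus B|$ by the definition of a pattern. If $C_i\subseteq B$ and $A\not\subseteq B$, then $w_i>0$, since each base point is on an edge of the copy. So all but at most $|A\setminus B|$ of the copies are clean or lie in $B$. If $A\subseteq B$ there are no exceptions, and if $A\not\subseteq B$ no copy lies in $B$. In both cases the lemma follows.
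\end{proof}

\subsection{Hrushovski constructions with guards}

Suppose the signature contains a ternary symbol $R$ of weight $1$, and that some of the other symbols are designated as \emph{coded}. To each coded $Q$, of arity $r$, assign a length $l>r+1$, with different lengths for different symbols. Let $\Omega_Q$ be the pattern with base $a_1,\dots,a_r$, body $c_1,\dots,c_l$, and edges
\[R(a_{\min(i,r)},c_i,c_{i+1})\qquad(1\leq i\leq l,\ c_{l+1}=c_1).\]
These are a version of the unblockable extensions of \cite{AM1}. Automorphisms of $\Omega_Q$ fix its base pointwise. Given a pattern $P$ with its base $A$ placed in a structure, put
\[\mu=\begin{cases}|A|+3&\text{if $P\cong\Omega_Q$ for some coded $Q$, and $Q(a_1,\dots,a_r)$ holds,}\\ |A|+2&\text{otherwise.}\end{cases}\]
An \emph{excess} is a family of $\mu+1$ disjoint copies of a pattern over the same base.

Suppose also that each symbol $Q(\bar z)$ is given a \emph{guard} $\gamma_Q(\bar z)$. This is a Boolean combination of atomic formulas and of formulas $d_{\Delta,h}(\bar x)\leq m$ with $\bar x\subseteq\bar z$. Guards are absolute between a structure and its strong substructures. We call $Q$ \emph{unguarded} if its guard is trivially true. We assume that $R$ and infinitely many unary symbols of weight $1$ are unguarded.

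\begin{defn}
$\K$ is the class of structures in which $\delta\geq0$ on all finite sets, there is no excess, and every edge $Q(\bar a)$ satisfies $\gamma_Q(\bar a)$.
\end{defn}

This class is elementary. It is closed under strong substructures, adding isolated points, and unions of strong chains. If the base of $P$ is contained in $A\subseteq E$, we say $P$ is \emph{realized in $E$ over $A$} if $E$ contains a copy of $P$ over that base whose body is disjoint from $A$. When $A\leq E$, such a copy gives an embedding of $A\oplus P$ onto a strong subset of $E$.

\begin{lem}[Amalgamation Lemma]\label{amalg}
Let $A'=A\oplus P\in\K$ be finite. There are a finite $\Delta$ and an $h$ with the following property. Suppose that $E\in\K$ is finite and contains the set $A$, that $E$ and $A'$ have the same $\Delta$-edges in $A$, and that $A\leq_{\Delta,h}E$. Then either $P$ is realized in $E$ over $A$, or $E\oplus P\in\K$.
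\end{lem}

\begin{proof}
Let $C$ be the body of $P$. Let $\Delta$ contain the symbols occurring in $A'$, the symbols mentioned by their guards, and each coded $Q$ for which $\Omega_Q$ has a body of size at most $|C|$. Let $h$ exceed the size bounds in those guards and $|A'|+(|A'|+4)|C|$.

Since $E\leq E\oplus P$, we have $\delta\geq0$ in $E\oplus P$, and the old edges satisfy their guards. The set $A\cup C$ has the same $\Delta$-edges in $E\oplus P$ as in $A'$, and $A\cup C\leq_{\Delta,h}E\oplus P$. So the new edges satisfy their guards too.

Suppose $E\oplus P$ has an excess. By Lemma \ref{counting}, one of its copies has body $C_1\subseteq C$. Hence its base $A_1$ is contained in $A\cup C$, its symbols are in $\Delta$, and the whole excess occupies a set $Y$ of size at most $h$. As $A'$ has no excess, $Y\not\subseteq A\cup C$. Apply Lemma \ref{counting} to the $\Delta$-reduct of $Y$ and its strong subset $Y\cap(A\cup C)$. We get a copy with body $C_2\subseteq E\setminus A$. Its edges lie in $E$, so $A_1\subseteq E$. By Observation \ref{itself}, the first copy is $P$ itself. Then $C_2$ realizes $P$ over $A$.
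\end{proof}

\subsection{The theory of the full structures}

Call $M\in\K$ \emph{full} if, whenever $A\leq M$ is finite and $A\oplus P\in\K$, the pattern $P$ is realized in $M$ over $A$. By Lemma \ref{amalg}, the union of a suitable chain of primitive extensions is full.

\begin{lem}\label{witness}
Let $M$ be full and let $\bar a\in M$ have distinct entries.
\begin{enumerate}[(a)]
\item Suppose $Q(\bar x,\bar y)$ has weight $|\bar y|$, its guard involves only $\bar x$, and $|\bar x|=|\bar a|$. Then $M\models\exists\bar y\,Q(\bar a,\bar y)\leftrightarrow\gamma_Q(\bar a)$.
\item Suppose $Q$ is coded and has arity $|\bar a|$. Then $Q(\bar a)$ holds if and only if there are $|\bar a|+3$ disjoint copies of $\Omega_Q$ over $\bar a$.
\end{enumerate}
\end{lem}

\begin{proof}
In each part, one direction follows from $M\in\K$. Suppose the other fails: in (a) the guard holds without a witness, or in (b) $Q(\bar a)$ holds with too few copies. Let $P$ be the single edge $Q(\bar a,\bar y)$ in case (a), and $\Omega_Q$ over $\bar a$ in case (b). Take a finite $E\leq M$ containing $\bar a$ and a largest family of disjoint copies of $P$ over $\bar a$. It suffices to show $E\oplus P\in\K$, since fullness then enlarges the family.

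Only an excess could prevent this. An excess has at least three copies, so each of its base points is on at least three edges. The new points are on at most two, so its base is in $E$. By Lemma \ref{counting} and Observation \ref{itself}, it consists of $P$ and $\mu$ further copies of $P$ over $\bar a$ in $E$. This contradicts our assumption.
\end{proof}

\begin{lem}\label{theory}
The full structures are the models of a complete, strongly minimal, flat, non-disintegrated theory. In it $\acl(\emptyset)$ is infinite, and $d$ is the dimension function of $\acl$.
\end{lem}

\begin{proof}
For each finite $A\oplus P\in\K$, take $\Delta,h$ from Lemma \ref{amalg}. Consider the sentence saying that $P$ is realized over every tuple which has the $\Delta$-diagram of $A$ and is $\leq_{\Delta,h}$ in the universe. Within $\K$, these sentences imply fullness. They also hold in a full structure, as we see by applying Lemma \ref{amalg} to the closure of the tuple. So fullness is elementary.

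By Lemma \ref{witness}(a), each unguarded unary symbol of weight $1$ is realized. Since $\delta\geq0$, this gives infinitely many points with $d=0$.

Work in a sufficiently saturated and homogeneous full structure. For finite $A$, the set $\cl(A)$ is finite and $A$-invariant, hence algebraic over $A$. Over a finite strong set, two realizations of a pattern have equal or disjoint bodies, because intersections of strong sets are strong. So there are finitely many. If $d(Av)=d(A)$, then $\cl(Av)$ is reached from $\cl(A)$ by primitive extensions, and thus $v\in\acl(A)$. Consequently, if $A$ is strong and $v\notin\acl(A)$, then $v$ is isolated in $Av$ and $Av$ is strong.

It follows that the isomorphisms between finite strong subsets of two $\w$-saturated full structures form a back-and-forth system. So the theory is complete. Moreover, over a finite strong $A$, all $v$ with $d(Av)>d(A)$ have the same type, which must be the unique non-algebraic type. This gives strong minimality and identifies $d$. A strong set consisting of a single $R$-edge shows that the theory is not disintegrated.

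For flatness, take a finite strong $B$ containing a basis of each $E_I=\bigcap_{i\in I}E_i$. Each $B\cap E_I$ is strong, with $\delta(B\cap E_I)=\dim E_I$. By inclusion-exclusion on points and edges, the alternating sum is at least $\delta(B\cap\bigcup_iE_i)\geq\dim\bigcup_iE_i$.
\end{proof}

\section{Technical approximation facts}

We use the convention that a computation of at most $s$ steps queries its oracle only below $s$. The first lemma is the part of the true stage machinery of \cite{Mo} that we need, with a direct proof.

\begin{lem}\label{true}
There are sets $\w=X_0\supseteq X_1\supseteq\cdots$, and finite sets $X_n[s]\subseteq[0,s]$ which contain $s$ and are recursive uniformly in $n,s$, such that:
\begin{enumerate}[(a)]
\item $\bigcap_nX_n$ is infinite;
\item if $s\in X_n$, then $X_n[s]=X_n\cap[0,s]$ and $X_{n+1}[s]\supseteq X_{n+1}\cap[0,s]$;
\item $X_n'\leq_TX_{n+1}$, uniformly in $n$.
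\end{enumerate}
\end{lem}

\begin{proof}
Put $X_0[s]=[0,s]$. Suppose that $X_n$ is infinite and $X_n[s]=X_n\cap[0,s]$ for $s\in X_n$. Let $K(s)$ be the set of $i<s$ such that $\Phi_i^{X_n[s]}(i)$ halts within $s$ steps. Along $X_n$, these sets increase to $X_n'$. If $|X_n[s]|\leq n+1$, put $a(s)=0$. Otherwise put
\[a(s)=\min\big((K(s)\setminus K(s^-))\cup\{s\}\big),\]
where $s^-$ is the predecessor of $s$ in $X_n[s]$. Define
\begin{align*}
X_{n+1}&=\{t\in X_n\mid K(t)\text{ and }X_n'\text{ agree below }a(t)\},\\
X_{n+1}[s]&=\{t\in X_n[s]\mid K(t)\text{ and }K(s)\text{ agree below }a(t)\}.
\end{align*}
For $t\leq s$ in $X_n$ we have $K(t)\subseteq K(s)\subseteq X_n'$, which gives the inclusion in (b). If $s\in X_{n+1}$ and $t\in X_{n+1}[s]$, then $a(t)\leq a(s)$, and so $t\in X_{n+1}$. This gives the equality in (b) for $n+1$.

Along $X_n$ we have $a(s)\to\infty$. So infinitely many $t\in X_n$ satisfy $a(t)\leq a(s)$ for all later $s\in X_n$, and these $t$ are in $X_{n+1}$. To decide whether $i\in X_n'$, find $t\in X_{n+1}$ with $a(t)>i$ and consult $K(t)$. This proves (c). Finally, the first $n+1$ elements of $X_n$ are in $X_{n+1}$, and hence by induction in every $X_m$. This proves (a).
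\end{proof}

From now until Section \ref{conclusion}, fix a non-empty set $S=\{\alpha_e\mid e\in\w\}$, where $\alpha_e=\sup_xf(e,x)$ and $f=\Phi^{0^{(\w+1)}}$ is total.

A \emph{task} is an even number $n\geq2$. It is a \emph{trap} if $n\equiv2\pmod4$, and a \emph{switch} otherwise. Recursively assign to each task a pair $(j_n,\bar b_n)$, consisting of a number and a possibly empty tuple of distinct numbers. Do this so that every pair is assigned to infinitely many traps and infinitely many switches. Put $k_n=|\bar b_n|$.

\begin{lem}\label{schedule}
There are strings $\sigma_n$, computable from $0^{(n)}$ uniformly in the task $n$, and numbers $g(e,n)\in\w$, computable from $e$ and $\sigma_n$, such that:
\begin{enumerate}[(a)]
\item $\liminf_ng(e,n)\geq\alpha_e$ for every $e$;
\item every pair is assigned to infinitely many exact traps and infinitely many exact switches, where $n$ is called \emph{exact} if $g(e,n)\leq\alpha_e$ for all $e$.
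\end{enumerate}
\end{lem}

\begin{proof}
Enumerate $0^{(\w+1)}$ relative to $0^{(\w)}$, one element at a time. Let $\tau_0$ be empty, and let $\tau_q$ be the $q$th approximation, restricted below the element just enumerated. Each initial segment of $0^{(\w+1)}$ is extended by almost all $\tau_q$, and infinitely many $\tau_q$ are initial segments of $0^{(\w+1)}$.

Put $\sigma_n=\tau_{q(n)}$, where $q(n)$ starts at $0$. It moves from $q$ to $q+1$ at the first task $n$ such that $\tau_{q+1}$ is computed within $n$ steps using only the columns $0,\dots,n$ of $0^{(\w)}$, and each of the first $q$ pairs has been assigned to a trap and to a switch while the value was $q$. Then $q(n)\to\infty$. Let $g(e,n)$ be the largest value $\Phi^{\sigma_n}(e,x)$, for $x\leq|\sigma_n|$, obtained within $|\sigma_n|$ steps, or $0$ if there is none. Part (a) is clear, and $n$ is exact whenever $\sigma_n$ is an initial segment of $0^{(\w+1)}$.
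\end{proof}

\section{Constructing $T$}

Let $\A_j$ be the structure on $\w$ in which $R$ is the $j$th r.e.\ ternary relation. Task $n$ acts against the \emph{opponent} $\A_{j_n}$, using the oracle $X_n$.

Here is the plan. Our model of dimension $\alpha_e$ will be built so that, at a certain stage associated with task $n$, the finite part constructed so far is cut down to dimension at most $g(e,n)$. A switch forces $\bar b_n$ to be dependent in the opponent. A trap forces $\bar b_n$ to extend to a tuple whose dimension is not $k_n$. Either kind of task may instead \emph{refute} the opponent, by making sure that it is not a model of $T$. Task $n$ asks only for things which the models with $e\leq j_n$ can supply. The models with $e>j_n$ will be told whether task $n$ refutes. For each $e$ this is finite information, since no opponent is refuted twice.

\subsection{The signature}

We use a recursive signature $\LL^+$ in which every symbol $Q$ has a \emph{level} $\lev(Q)$. The function $N$ is defined below.

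\begin{center}
\begin{tabular}{llll}
symbol & arity & weight & level\\\hline
$R$ & $3$ & $1$ & $0$\\
$U_i$ \ ($i\in\w$) & $1$ & $1$ & $0$\\
$H_{n,t,p}$ \ ($n$ a task, $t\geq n$, $1\leq p\leq N(t)$) & $N(t)$ & $p$ & $n$\\
$V_n$ \ ($n$ a switch) & $k_n+1$ & $1$ & $n$\\
$F_n$ \ ($n$ a trap) & $2k_n+1$ & $k_n+1$ & $n$\\
$G_{n,t}$ \ ($n$ a trap, $t\in\w$) & $2k_n+2$ & $1$ & $n+2t+4$\\
$Z_{Q,w}$ \ ($Q\in\PP_n\cup\{F_n\}$, $w\in\w$) & $\arity(Q)+1$ & $1$ & $n$\\
$Q^-$ & $\arity(Q)+1$ & $1$ & $\lev(Q)-1$
\end{tabular}
\end{center}

There is a symbol $Q^-$ for every symbol $Q$ of positive level other than the $F_n$. The \emph{chain} of $Q$ is $Q,Q^-,Q^{--},\dots$, down to level $0$. For a trap $n$, the set $\PP_n$ consists of the symbols of level greater than $n$ in the chains of the $G_{n,t}$. We write $\hd_n(\bar z)$ for the first $2k_n+1$ entries of $\bar z$.

Let $\LL_s$ be the finite set of symbols in whose names all the indices $i,n,t,w$ are at most $s$. An \emph{$s$-attempt} is a pattern with symbols in $\LL_s$, base contained in $[0,N(s))$, and body of size at most $s$, taken up to isomorphism over its base. There are finitely many. Put $N(0)=0$ and
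\[N(s+1)=N(s)+(s+1)(1+\text{the number of $s$-attempts}).\]
This defines $N$ and the $\LL_s$ by simultaneous recursion.

The coded symbols are those of level $0$ other than $R$, with recursively assigned increasing lengths. For each symbol $Q$ other than the $F_n$, define an $\{R\}$-formula $\varphi_Q$ as follows. Let $\varphi_R$ be $R$. For coded $Q$, the formula $\varphi_Q(\bar x)$ says that $\bar x$ has distinct entries and there are $|\bar x|+3$ disjoint copies of $\Omega_Q$ over $\bar x$. For $Q$ of positive level, it says that $\bar x$ has distinct entries and $\neg\exists y\,\varphi_{Q^-}(\bar x,y)$.

At level $0$ these formulas are existential and $R$ occurs only positively. So if $\lev(Q)=n\geq1$, then $\varphi_Q$ defines a $\Pi^0_n$ set in $\A_j$. This set is $X_n$-recursive, uniformly in $Q$ and $j$.

\subsection{The strategies}

By recursion on $n$ we define programs $\Pi_n$, to be run with oracle $X_n$. Each program \emph{starts} at some step, and if $n$ is a task it may \emph{signal} then or later. If it signals, the \emph{milestone} $s_n$ is the least $s\in X_n$ such that it signals within $s$ steps.

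The programs $\Pi_0$ and $\Pi_1$ start at once. For $n\geq2$, the program $\Pi_n$ first determines which tasks $m<n$ have milestones, and computes those milestones. If $n$ is a task, it also computes $\sigma_m$ for the tasks $m\leq n$, and determines which tasks $m<n$ are refuting. This information is its \emph{report}. Lemma \ref{true}(c) makes the computation possible, because signalling is $\Sigma^0_1(X_m)$ and refuting, defined below, is $\Sigma^0_2(X_m)$. The program then waits until its running time exceeds $n$ and all the reported milestones, and starts. In particular $s_n>n$, and the milestones increase with $n$.

A task $n$ is \emph{cancelled} if some earlier task with the same opponent is refuting, or if $n$ is a switch and $k_n\leq g(e,n)$ for some $e\leq j_n$. Write $\A=\A_{j_n}$.

\smallskip\noindent\textbf{Switches.} If $n$ is cancelled, $\Pi_n$ signals at the step at which it starts. Otherwise it searches for $y$ with $\A\models\varphi_{V_n}(\bar b_n,y)$, and signals when it finds one. The switch is \emph{refuting} if $\Pi_n$ never signals.

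\smallskip\noindent\textbf{Traps.} The program $\Pi_n$ signals at the step at which it starts. It keeps a counter, initially $0$, whose limit we call $W_n\leq\w$. The trap is \emph{refuting} if $W_n<\w$. If $n$ is cancelled, the counter simply increases forever.

Suppose $n$ is not cancelled. A \emph{claim} is a formal expression $Q(\bar z)$, where $Q\in\PP_n\cup\{F_n\}$ has even level and $\bar z$ is a tuple of distinct numbers. It is \emph{$w$-certified} if $\A\models\exists y\,\varphi_{Z_{Q,w}}(\bar z,y)$. Put $\Gamma_0=\emptyset$. While the counter is $w$, the program searches for a finite set of claims $\Gamma_{w+1}\supseteq\Gamma_w$ such that:
\begin{enumerate}[(T1)]
\item every claim in $\Gamma_{w+1}$ is $(w+1)$-certified;
\item $\Gamma_{w+1}$ contains a claim $F_n(\bar x)$ with $\bar x$ extending $\bar b_n$, and the tuple of each of its claims begins with this $\bar x$;
\item $\Gamma_{w+1}$ contains a claim $G_{n,w}(\bar x,y)$;
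\item for each $Q(\bar z)\in\Gamma_w$ with $Q\neq F_n$, and each $y\leq w$ not in $\bar z$, there is $y'$ such that either $Q^{--}(\bar z,y,y')\in\Gamma_{w+1}$, or $\lev(Q^{--})=n$ and $\A\models\varphi_{Q^{--}}(\bar z,y,y')$.
\end{enumerate}
These conditions are r.e.\ in $X_n$. When such a set is found, the counter becomes $w+1$. Note that $\bar x$ does not depend on $w$.

\subsection{The guards}

Let $\LL$ be $\LL^+$ without the symbols $F_n$ of the non-refuting traps.

For a trap $n$ and $t\in\w$, let $m(n,t)$ be the least task $m>n$ with a milestone $s_m\geq t$. Every trap has a milestone, so $m(n,t)\leq\max(n,t)+4\leq\lev(G_{n,t})$. Define
\[\lambda(Q)=\begin{cases}\min(\lev(Q),m(n,t))&\text{if $Q\in\PP_n$ is in the chain of $G_{n,t}$,}\\ \lev(Q)&\text{otherwise.}\end{cases}\]
For a task $m$ with a milestone, put
\[\Delta_m=\{Q\in\LL\cap\LL_{s_m}\mid\lambda(Q)\leq m,\ Q\neq F_m\},\qquad d_m=d_{\Delta_m,N(s_m)}.\]
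A symbol in $\PP_n\cap\LL_{s_m}$ belongs to $\Delta_m$ exactly when $n<m$. Thus $\Delta_m$ can be computed from $s_m$ and the report of $\Pi_m$. The sets $\Delta_m$ increase to $\LL$.

Call a task $m>n$ \emph{safe} for the trap $n$ if, for every $e\leq j_n$,
\[g(e,m)<k_n\qquad\text{or}\qquad g(e,n')>k_n\text{ for all tasks }n'\in(n,m].\]
The guards on $\LL$ are as follows.
\begin{itemize}
\item $Q^-(\bar z,y)$ has the guard $\neg Q(\bar z)$.
\item If $Q\in\PP_n\cup\{F_n\}$ and $w\geq W_n$, then $Z_{Q,w}(\bar z,y)$ has the guard $Q(\bar z)\wedge F_n(\hd_n(\bar z))$.
\item If $n$ is not refuting, then $V_n(\bar x,y)$ has the guard $d_n(\bar x)<k_n$.
\item If $n$ is not refuting and $m=m(n,t)$ is safe for $n$, then $G_{n,t}(\bar x,y)$ has the guard $d_m(\bar x)\neq k_n$.
\item All other symbols are unguarded.
\end{itemize}
The guard of $G_{n,t}$ can be computed from $s_m$ and the report of $\Pi_m$, where $m=m(n,t)$.

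Let $\hat T$ be the theory of the full $\LL$-structures, and let $T$ be its reduct to $\{R\}$.

\begin{lem}\label{defexp}
$\hat T$ is a definitional expansion of $T$, in which $\varphi_Q$ defines $Q$. Hence $T$ is strongly minimal, flat and non-disintegrated, and its model $M_k$ has dimension $k$.
\end{lem}

\begin{proof}
That $\varphi_Q$ defines $Q$ follows by induction on level from Lemma \ref{witness}. If $F_n\in\LL$, then Lemma \ref{witness}(a) gives $F_n(\bar x)\leftrightarrow\exists y\,Z_{F_n,W_n}(\bar x,y)$. The rest follows from Lemma \ref{theory}. The prime model has dimension $0$ because $\acl(\emptyset)$ is infinite.
\end{proof}

\section{Building the recursive models of $T$}

Fix $e$. We build a recursive model of $T$ of dimension $\alpha_e$. Call a task $n$ \emph{open} if $e\leq j_n$ or $n$ is refuting. Cancelled tasks are not refuting, so each opponent is refuted at most once. Hence the set of open tasks is recursive.

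At stage $s$, we may run $\Pi_n$ for $s$ steps with oracle $X_n[s]$. What happens in this run is said to \emph{appear} at stage $s$. In particular, $n$ appears to have milestone $t$ if $t$ is the least element of $X_n[s]$ such that the run signals within $t$ steps. A run with a malformed report is treated as not having started. If $s\in X_n$, then all appearances concerning $\Pi_n$ are correct, and $n$ appears to have a milestone exactly when $s_n$ exists and $s_n\leq s$.

We will enter $\LL^+$-edges on $\w$, each with a \emph{grade}. An edge of grade $r$ entered at stage $t$ is \emph{true} if $t\in X_r$. It is \emph{believed} at stage $s\geq t$ if $t\in X_r[s]$. Lemma \ref{true}(b) gives the following.

\begin{obs}\label{belief}
At a stage $s\in X_r$, an edge of grade at most $r$ is believed if and only if it is true, and every true edge of grade $r+1$ is believed.
\end{obs}

\subsection*{Construction:}

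Stage $s$ begins with the universe $[0,N(s))$ and has three steps.

\smallskip\noindent\emph{Step 1: cutting.} Suppose some task $n\leq s$ appears to have milestone $s$, and take the least one. Form the structure $B$ of believed edges of grade at most $n$, omitting the $F_m$-edges for those $m<n$ which the apparent report of $\Pi_n$ lists as non-refuting. Compute $p=\delta(B)-g(e,n)$, again from the apparent report. If $p>0$, enter the \emph{cut} $H_{n,s,p}(0,1,\dots,N(s)-1)$ with grade $n$.

\smallskip\noindent\emph{Step 2: attaching.} Consider the $s$-attempts in turn. Tentatively attach the attempt, using the least unused numbers for its body. Give each tentative edge $Q(\bar z)$ a grade by the first rule that applies.
\begin{enumerate}[(i)]
\item If $Q\in\PP_n$ and $F_n(\hd_n(\bar z))$ is believed or tentative, the grade is $n$. We call the edge \emph{pinned}.
\item If $Q\in\PP_n$ is in the chain of $G_{n,t}$, and some task $m\in(n,\lev(Q)]$ appears to have a milestone $\geq t$, the grade is the least such $m$.
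\item Otherwise the grade is $\lev(Q)$.
\end{enumerate}
Let $E$ be the structure of all believed and tentative edges, and let $E_r$ retain only those of grade at most $r$. Accept the attempt, and enter its edges, if $E$ has no excess and each tentative edge, of grade $r$ say, meets the following conditions.
\begin{enumerate}[(C1)]
\item $\Pi_r$ appears to have started.
\item If the edge is $Q^-(\bar z,y)$, then $E\models\neg Q(\bar z)$.
\item If it is an $F_n$-edge, then $n$ is open.
\item If it is $Z_{Q,w}(\bar z,y)$ with $Q\in\PP_n\cup\{F_n\}$, then the counter of $\Pi_n$ appears to exceed $w$, or $E_n\models Q(\bar z)\wedge F_n(\hd_n(\bar z))$.
\item If it is a $V_n$-edge and $n$ appears to have a milestone, then its guard holds in $E_n$. If it is a $V_n$-edge and $n$ does not appear to have a milestone, then $n$ is open.
\item If it is an unpinned $G_{n,t}$-edge, then its grade came from rule (ii), and its guard holds in $E_r$.
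\end{enumerate}
In (C5) and (C6), the guard is computed from the apparent report and milestone of $\Pi_r$, taking $m(n,t)$ to be $r$ in (C6). An attempt which is not accepted is discarded.

\smallskip\noindent\emph{Step 3: padding.} Add isolated points to make the universe $[0,N(s+1))$. By the choice of $N$, at least $s+1$ points are added.

\subsection*{Verification:}

At any moment, the \emph{true structure} consists of the current universe and the true edges entered so far. The \emph{real structure} is its reduct to $\LL$. Let $M$ be the $\LL$-structure on $\w$ obtained in the limit.

An edge other than a cut is entered at the moment its largest point is created. A cut made at stage $s$ uses a symbol whose entire chain is outside $\LL_{s-1}$. So no edge is entered twice. All edges of level $0$ have grade $0$ and are true. Hence the reduct of $M$ to $\{R\}$ is recursive. We show that $M$ is full and has dimension $\alpha_e$.

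\begin{lem}\label{grades}
A true edge $Q(\bar z)$ with $Q\in\PP_n$ is pinned if and only if $F_n(\hd_n(\bar z))$ is a true edge. In that case its grade is $n<\lambda(Q)$. Every true edge $Q(\bar z)$ which is not pinned has grade $\lambda(Q)$.
\end{lem}

\begin{proof}
We may assume $Q\in\PP_n$ is in the chain of $G_{n,t}$. Let the edge receive grade $r$ at stage $s\in X_r$. Since $r\geq n$, the $F_n$-edges believed at stage $s$ are the true ones. No $F_n$-edge is entered on $\hd_n(\bar z)$ afterwards. This proves the statements about pinned edges.

Suppose the edge is not pinned. By (C1), $\Pi_r$ has started, so all milestones of tasks below $r$ have passed. They appear correctly at stage $s$. Rules (ii) and (iii) therefore give $r\leq m(n,t)$. If $r<\lev(Q)$, then $r$ correctly appears to have a milestone $\geq t$, so $r=m(n,t)$. In either case $r=\lambda(Q)$.
\end{proof}

For a task $n$ with a milestone, let $B_n$ be the real structure just after Step 1 of stage $s_n$.

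\begin{lem}\label{cuts}\leavevmode
\begin{enumerate}[(a)]
\item Every edge of $B_n$ has its symbol in $\Delta_n$, and $\delta(B_n)\leq g(e,n)$.
\item The real structure always satisfies $\delta\geq0$. Step 1 of stage $s_n$ replaces its function $d$ by $\min(d,g(e,n))$. All other changes to the true and real structures are strong extensions.
\item If $B$ is $B_n$ or a later real structure, then $B\leq_{\Delta_n,h}M$ for all $h$. So $B$ and $M$ agree about $d_n$ on tuples from $B$.
\end{enumerate}
\end{lem}

\begin{proof}
Attaching a body with some of the edges of a pattern is a strong extension, and so is padding. A cut of grade $n$ can be true only if it is made at stage $s_n$. At that stage Step 1 does select $n$, since appearances are correct for all tasks up to $n$.

By (C1), all true edges entered before stage $s_n$ have grade at most $n$. If $n$ is a trap, they even have grade less than $n$. So the structure $B$ formed in Step 1 is exactly the real structure, and it has no $F_n$-edge. An unpinned edge $Q(\bar z)$ of $B$ has $\lambda(Q)\leq n$ by Lemma \ref{grades}. A pinned one has its symbol in $\PP_{n'}\cap\LL_{s_n}$ for some $n'<n$. In both cases the symbol is in $\Delta_n$, as is the symbol of the cut.

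Step 1 changes $\delta$ only on the whole universe, where it becomes $\min(\delta(B),g(e,n))$. This proves (a) and (b). Later true cuts have symbols outside $\LL_{s_n}$, which gives (c).
\end{proof}

The next lemma explains why a stage may safely be wrong about edges of high grade.

\begin{lem}\label{noexcess}
The true structure never has an excess.
\end{lem}

\begin{proof}
When a cut is entered, it is the only edge with its symbol, and that symbol is not coded. So it creates no excess. Padding creates none either.

Suppose the first excess is created by an attempt accepted at stage $s$. By Lemma \ref{counting}, one of its copies is clean over the previous true structure. The edges of this copy are new and true. Let $r$ be their largest grade, so that $s\in X_r$.

We claim that all edges of all copies in the excess have grade at most $r$. Let $Q(\bar z')$ correspond to the edge $Q(\bar z)$ of the clean copy. If $Q(\bar z)$ is unpinned, then by Lemma \ref{grades} the grade of $Q(\bar z')$ is at most $\lambda(Q)\leq r$. Otherwise $Q(\bar z)$ has grade $n\leq r$ and $F_n(\hd_n(\bar z))$ is a true edge. This $F_n$-edge either lies in the common base or, by cleanness, belongs to the copy. In both cases $F_n(\hd_n(\bar z'))$ is a true edge, so $Q(\bar z')$ also has grade $n$.

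Thus all edges of the excess are in the structure $E$ of Step 2. The value of $\mu$ depends only on edges of level $0$, on which $E$ is correct. So $E$ has an excess, and the attempt was not accepted.
\end{proof}

\begin{lem}\label{guards}
Every edge of $M$ satisfies its guard. Hence $M\in\K$.
\end{lem}

\begin{proof}
Consider a true edge with a non-trivial guard, entered with grade $r$ at stage $s\in X_r$. By Observation \ref{belief}, $E_r$ consists of the true edges of grade at most $r$ present when the attempt is accepted.

\smallskip\noindent\emph{Case 1: the edge is $Q^-(\bar z,y)$.} Suppose $Q(\bar z)$ is true. It was entered no later than our edge: for a cut, this is because $Q^-$ is unavailable before the cut is made. If our edge is pinned, then so is $Q(\bar z)$, with the same grade. Otherwise $Q(\bar z)$ has grade at most $\lambda(Q)\leq\lambda(Q^-)+1=r+1$. By Observation \ref{belief}, $Q(\bar z)$ is in $E$, contrary to (C2).

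\smallskip\noindent\emph{Case 2: it is a $Z_{Q,w}$-edge with $w\geq W_n$.} Here $r=n$ and the counter never exceeds $w$. So (C4) gives the guard.

\smallskip\noindent\emph{Case 3: it is an unpinned $G_{n,t}$-edge, or a $V_n$-edge with $s\geq s_n$.} Here $r=m(n,t)$ or $r=n$, respectively, and $s\geq s_r$. The guard is a condition on $d_r$, and it was computed correctly. All true $\Delta_r$-edges have grade at most $r$, so it held in the real structure. It holds in $M$ by Lemma \ref{cuts}(c).

\smallskip\noindent\emph{Case 4: it is $V_n(\bar x,y)$ with $s<s_n$.} The switch $n$ is open and not refuting, so $e\leq j_n$. It is not cancelled, because $\Pi_n$ has started by step $s$ without signalling. Hence $g(e,n)<k_n$. Since $\bar x\subseteq B_n$, Lemma \ref{cuts}(a) gives $d_n(\bar x)\leq\delta(B_n)<k_n$.

\smallskip\noindent\emph{Case 5: it is a pinned edge $G_{n,t}(\bar x,y)$.} As the guard is non-trivial, $n$ is not refuting and $m=m(n,t)$ is safe for $n$. The edge $F_n(\bar x)$ is true, so $n$ is open, and thus $e\leq j_n$.

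Let $B$ and $B'$ be the real structures just before and just after the attempt that entered $F_n(\bar x)$. This happened after $B_n$ was formed. If $\bar x\subseteq Y\subseteq B'$, the edges of that attempt which lie in $Y$ have total weight at most $|Y\setminus B|$. One of them is $F_n(\bar x)$, which has weight $k_n+1$ and is not an $\LL$-edge. Therefore
\[\delta(Y)\geq\delta(Y\cap B)+k_n+1>k_n.\]
So $d(\bar x)>k_n$ in $B'$. If $B'$ comes after $B_m$, then $d_m(\bar x)>k_n$ in $B'$, and hence in $M$ by Lemma \ref{cuts}(c).

Suppose instead that $B'$ comes before $B_m$. By Lemma \ref{cuts}(a) and (c), the value of $d_m(\bar x)$ in $M$ is the value of $d(\bar x)$ in $B_m$. By Lemma \ref{cuts}(b), this is the minimum of a number greater than $k_n$ and of the numbers $g(e,n')$ for certain tasks $n'\in(n,m]$, one of which is $m$. Since $m$ is safe for $n$ and $e\leq j_n$, this minimum is not $k_n$.

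\smallskip
Together with Lemmas \ref{cuts}(b) and \ref{noexcess}, this shows $M\in\K$.
\end{proof}

\begin{lem}
$M$ is full.
\end{lem}

\begin{proof}
Let $A\leq M$ be finite with $A\oplus P\in\K$, and suppose $P$ is not realized in $M$ over $A$. Let $l$ bound the levels of the symbols of $P$. Choose $s\in\bigcap_nX_n$ so large that $A\subseteq[0,N(s))$ and $P$ is an $s$-attempt. Require also that by step $s$ the programs $\Pi_r$ with $r\leq l$ have started, their milestones have passed, and the counter of $\Pi_n$ exceeds $w$ whenever $P$ uses a symbol $Z_{Q,w}$ of level $n$ with $w<W_n$.

At stage $s$, the believed edges are exactly the true ones. Let $B^+$ and $B$ be the true and real structures when $P$ is considered, so $E=B^+\oplus P$. Later cuts are made on larger sets, so $B$ is a substructure of $M$. Lemma \ref{amalg} gives $\cl(B)\oplus P\in\K$, with the closure taken in $M$. Hence $B\oplus P$ has no excess. By Lemmas \ref{counting} and \ref{noexcess}, an excess in $E$ would have a copy made of edges of $P$. It would then use only symbols from $\LL$, and lie in $B\oplus P$. So $E$ has no excess.

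Since $A\oplus P\leq B\oplus P$, the tentative edges satisfy their guards in $B\oplus P$. This gives (C2), and (C1) holds by the choice of $s$. The proof of Lemma \ref{grades} applies to the tentative edges. Thus $E_r$ contains all the $\Delta_r$-edges of $E$ relevant to (C5) and (C6). Likewise, when the guard in (C4) holds, the edges it mentions have grade $n$. So these guards hold where they are tested. Finally, a trap with $F_n\in\LL$ and a switch with no milestone are refuting, hence open. All of (C1)--(C6) hold, so $P$ is accepted and its edges are true. This is a contradiction.
\end{proof}

\begin{cory}\label{lower}
$S\subseteq\SRM(T)$.
\end{cory}

\begin{proof}
The reduct of $M$ to $\{R\}$ is a recursive model of $T$, and it remains to find its dimension. Every finite set is contained in $B_n$ for some exact trap $n$, and $\delta(B_n)\leq g(e,n)\leq\alpha_e$. So $\dim M\leq\alpha_e$.

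Let $k\leq\alpha_e$ be finite. By Lemma \ref{schedule}(a), there is a stage $s\geq k$ beyond all milestones $s_n$ with $g(e,n)<k$. Any $k$ of the isolated points added at stage $s$ form a set with $d=k$. By Lemma \ref{cuts}(b), this never changes. So $\dim M=\alpha_e$.
\end{proof}

\section{Defeating other models}

Suppose $\A=\A_j$ is a model of $T$. By Lemma \ref{defexp}, we may regard $\A$ as a full $\LL$-structure. For each tuple $\bar x$ of $\A$ we have $d_m(\bar x)\geq d(\bar x)$, with equality for all sufficiently large tasks $m$ that have a milestone.

\begin{lem}\label{norefute}
No task $n$ with $j_n=j$ is refuting.
\end{lem}

\begin{proof}
If $n$ were a refuting switch, then $V_n$ would be unguarded. By Lemma \ref{witness}(a) we would have $\A\models\exists y\,V_n(\bar b_n,y)$, and $\Pi_n$ would signal.

Suppose $n$ is a refuting trap, and put $w=W_n$. Then $F_n\in\LL$, and $F_n$ and all the $G_{n,t}$ are unguarded. The claims in $\Gamma_w$ are $w$-certified, so they hold in $\A$ by the guards of the $Z_{Q,w}$. If $w>0$, one of them is $F_n(\bar x)$. If $w=0$, Lemma \ref{witness}(a) provides $\bar x$ extending $\bar b_n$ with $\A\models F_n(\bar x)$. The same lemma provides $y$ with $\A\models G_{n,w}(\bar x,y)$. Further, if $Q(\bar z)\in\Gamma_w$ with $Q\neq F_n$, and $y\notin\bar z$, then $\A\models\neg Q^-(\bar z,y)$, so $\A\models\exists y'\,Q^{--}(\bar z,y,y')$.

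Hence $\Gamma_w$ extends to a finite set of claims which hold in $\A$ and satisfy (T2)--(T4). Each of these claims $Q(\bar z)$ satisfies the guard of $Z_{Q,w+1}$, so it is $(w+1)$-certified by Lemma \ref{witness}(a). The search for $\Gamma_{w+1}$ therefore succeeds, contradicting $w=W_n$.
\end{proof}

\begin{lem}\label{trapped}
If $n$ is a trap with $j_n=j$, then $\bar b_n$ extends to a tuple $\bar x$ such that $\A\models d_m(\bar x)\neq k_n$ for every task $m$ which has a milestone and is safe for $n$.
\end{lem}

\begin{proof}
By Lemma \ref{norefute}, $n$ is neither cancelled nor refuting, so every $\Gamma_w$ is defined. Let $\bar x$ be the tuple in (T2). We show by induction on level that each claim $Q(\bar z)\in\bigcup_w\Gamma_w$ with $Q\neq F_n$ holds in $\A$. Given $y\notin\bar z$, condition (T4) and the inductive hypothesis yield $y'$ with $\A\models Q^{--}(\bar z,y,y')$. So $\A\models\neg Q^-(\bar z,y)$. As $y$ was arbitrary, $\A\models Q(\bar z)$.

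By (T3), $\bar x$ therefore satisfies the guard of every $G_{n,t}$. Given $m$, take $t=s_m$, so that $m(n,t)=m$.
\end{proof}

\begin{lem}\label{upper}
$\dim\A\in S$.
\end{lem}

\begin{proof}
Suppose first that $\A$ has a finite basis $\bar b$ of size $k\notin S$. By Lemma \ref{schedule}, there is a trap $n$ with $(j_n,\bar b_n)=(j,\bar b)$ so large that $g(e,n')>k$ whenever $e\leq j$, $\alpha_e>k$ and $n'>n$. Every other $e\leq j$ has $\alpha_e<k$. So every exact trap $m>n$ is safe for $n$. Lemma \ref{trapped} gives $\bar x\supseteq\bar b$ with $d_m(\bar x)\neq k$ for infinitely many $m$. Then $d(\bar x)\neq k$, which is impossible since $\bar b$ is a basis.

Now suppose that $\A$ has infinite dimension and $\w\notin S$. Choose an independent tuple $\bar b$ longer than $\max_{e\leq j}\alpha_e$, and an exact switch $n$ with $(j_n,\bar b_n)=(j,\bar b)$. By exactness and Lemma \ref{norefute}, $n$ is neither cancelled nor refuting. So $\A\models\exists y\,V_n(\bar b,y)$. The guard of $V_n$ gives $d(\bar b)\leq d_n(\bar b)<|\bar b|$, a contradiction.
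\end{proof}

\section{The characterization}\label{conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
(3)$\Rightarrow$(2). Let $S\neq\emptyset$. Every recursive model of $T$ is isomorphic to some $\A_j$, so Corollary \ref{lower} and Lemma \ref{upper} give $\SRM(T)=S$. Lemma \ref{defexp} gives the other properties of $T$.

For $S=\emptyset$, apply Section \ref{background} to the signature consisting of $R$ and coded unary symbols $U_i$ of weight $1$, with recursively assigned lengths. Give $U_i$ the guard $x\neq x$ if $i\in0'$, and leave it unguarded otherwise. By Lemma \ref{witness}, the theory of the full structures is a definitional expansion of its reduct to $\{R\}$, and the existential sentence $\exists x\,\varphi_{U_i}(x)$ holds exactly when $i\notin0'$. So the reduct has no recursive model, and Lemma \ref{theory} gives its other properties.

(2)$\Rightarrow$(1) is immediate.

(1)$\Rightarrow$(3). This refines the calculation in \cite{Ni}. Let $S=\SRM(T)\neq\emptyset$, so that $T\leq_T0^{(\w)}$. The elementary diagrams of recursive structures are uniformly $0^{(\w)}$-recursive. Hence the indices of recursive models of $T$ form a $\Pi^0_1(0^{(\w)})$ set, and $0^{(\w+1)}$ can list these models as $\mathcal B_0,\mathcal B_1,\dots$.

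By \cite{BL}, there are a formula $\theta(\bar y)$ isolating a complete type, a formula $\psi(x,\bar y)$, and $p<\w$ with the following property: for every $k\leq\w$ and every $\bar a\in M_k$ satisfying $\theta$, the set $\psi(M_k,\bar a)$ is strongly minimal and has dimension $p+k$ over $\bar a$. So $\mathcal B_e\cong M_l$ for some $l\geq k$ if and only if $\mathcal B_e$ contains a realization $\bar a$ of $\theta$ and $p+k$ realizations of $\psi(x,\bar a)$ which are independent over $\bar a$. Independence of a given tuple is $\Pi^0_1(0^{(\w)})$. Thus the set of such pairs $(e,k)$ is r.e.\ in $0^{(\w+1)}$. Let $f(e,x)$ be the largest $k$ such that $(e,k)$ is enumerated within $x$ steps, or $0$ if there is none. Then $\mathcal B_e\cong M_{\sup_xf(e,x)}$, and $f$ witnesses (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Put $Y=0^{(\w+1)}$, so that $\Sigma^0_{i+1}(0^{(\w)})=\Sigma^0_i(Y)$ for $i\geq1$.

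(a) The finite members of a $Y$-limitwise monotonic set form a $\Sigma^0_2(Y)$ set. Conversely, suppose $k\in S\cap\w$ if and only if $\exists a\,\forall x\,\chi(k,a,x)$, with $\chi\leq_TY$. Put $f(0,x)=x$. Put $f(\langle k,a\rangle+1,x)=k$ if $\chi(k,a,x')$ holds for all $x'\leq x$, and $f(\langle k,a\rangle+1,x)=x$ otherwise. The set of suprema is $S$.

(b) By (a), we may assume $\emptyset\neq S\subseteq\w$. Then $S$ is the range of a $Y$-recursive function $u$, and we take $f(e,x)=u(e)$.

(c) Khoussainov, Nies and Shore \cite{KNS} constructed a $\Delta^0_2$ subset of $\w$ which is not limitwise monotonic. Relativize their construction to $Y$.
\end{proof}

\end{document}
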